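\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{subtheorem}[subsubsection]{Theorem}
\newtheorem{sublemma}[subsubsection]{Lemma}
\newtheorem{subcorollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[subsection]{Notations and Conventions}
\newtheorem{example}[subsection]{Example}
\newtheorem{subremark}[subsubsection]{Remark}
\newtheorem{anitem}[subsubsection]{}
\newtheorem{blank}[subsection]{}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sp}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Root Stacks, Sheaves of Spectra, and an Integral Converse to the
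Decomposition Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the direct summands of the complexes $Rf_*\Z$, where $f$ runs
through the projective morphisms from smooth varieties to a given smooth
complex variety $Y$. Once $(\dim Y+1)!$ is inverted, the decomposition theorem
is the only constraint: a constructible complex occurs as soon as its
rationalization is semi-simple of geometric origin. At the remaining primes
there is exactly one further obstruction, which comes from stable homotopy
theory.
\end{abstract}

\section{Introduction}

Let $f:X\to Y$ be a projective morphism of complex varieties, with $X$ smooth.
By the decomposition theorem \cite{BBD}, the complex $Rf_*\Q$ is a direct sum
of shifted simple perverse sheaves. See \cite{dCM} for a survey, and
\cite{Sun} for the extension to Artin stacks with affine stabilizers. With
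integral or finite coefficients the theorem is false, and its failure governs
much of modular representation theory.

It is natural to ask what survives. Parity sheaves \cite{JMW} and geometric
extensions \cite{HW} single out certain summands of direct images as
substitutes for intersection complexes, and the weight filtration on
cohomology exists integrally \cite{GS}. One might therefore hope for an
integral notion of purity restricting the summands of $Rf_*\Z$. In the other
direction, \cite{Wil} shows that the torsion can be very large, even for
Schubert varieties. In this article we describe all the summands, for smooth
$Y$. We know of no earlier description of them, even over a curve.

\begin{blank}\label{def}
Let $Y$ be a smooth connected quasi-projective complex variety of dimension
$d$, and let $D^b_c(Y)$ be its bounded constructible derived category with
coefficients in $\Z$. A morphism in $D^b_c(Y)$ is \textit{realizable} if it
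factors through $Rf_*\Z[n]$, for some integer $n$ and some projective morphism
$f:X\to Y$ with $X$ smooth. An object is \textit{realizable} if its identity
is, that is, if it is a direct summand of such a complex.

A complex of $\Q$-sheaves is called \textit{semi-simple of geometric origin}
if it is a finite direct sum of shifts of simple perverse sheaves, each of
which is a summand of some $Rf_*\Q[n]$ as above. By the decomposition theorem,
$K\otimes\Q$ has this property whenever $K$ is realizable.
\end{blank}

Away from the small primes, the result reads as follows.

\begin{theorem}\label{main}
Let $\Lambda=\Z[1/(d+1)!]$ and let $K\in D^b_c(Y)$. The following are
equivalent.

\emph{(i)} $K\otimes\Q$ is semi-simple of geometric origin.

\emph{(ii)} There are a smooth connected variety $X$, a projective morphism
$f:X\to Y$ and an integer $n$ such that $K\otimes\Lambda$ is a direct summand
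of $Rf_*\Lambda[n]$.
\end{theorem}

Thus, over $\Lambda$, every integral form of the intersection complex of every
closed subvariety of $Y$ occurs, and so does every torsion complex. The
version over $\Z$ is (\ref{general}). It says that $K$ is realizable if and
only if (i) holds and $K$ is a summand of the chain complex of a sheaf of
spectra. The second condition cannot be dropped at any prime
(\ref{steenrod}). It does hold for $Rg_*(\Z/n)$ and $Rg_!(\Z/n)$, for an
\textit{arbitrary} morphism $g:Z\to Y$ of varieties. So modulo $n$, the
summands of direct images do not distinguish smooth projective varieties over
$Y$ from singular or open ones.

Let us explain the method. Near a fiber of multiplicity $n$ of an elliptic
surface, $Rf_*(\Z/n)$ contains $Rj_*(\Z/n)$, where $j$ is the inclusion of the
punctured disk. The reason is that $f$ factors through a root stack. Root
stacks along a divisor look like the whole variety with rational coefficients,
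and in the limit they look like the complement of the divisor with finite
coefficients. Using this fact and its Verdier dual, we show that an integral
class on any variety is realizable once a multiple of it is pulled back from a
smooth variety projective over $Y$ (\ref{criterion}). It remains to build a
variety on which a given class becomes divisible by an integer $m$, without
losing the dual class. We do this first with sheaves of spaces, in the stable
range, and then algebraize by Artin's comparison theorem.

Several ingredients are borrowed. The behavior of root stacks in the limit is
well known in logarithmic geometry; see \cite{CSST}. Their approximation by
varieties is the construction of Godeaux and Serre \cite{Ser}, in the form of
Kresch and Vistoli \cite{KV}. The variety in (\ref{model}) is modeled on the
quadrics of Asok, Doran and Fasel \cite{ADF}. The use of Steenrod operations
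in (\ref{steenrod}) is in the spirit of Carlsson's counterexample to
Steenrod's problem \cite{Car}.

\textbf{Organization.} In \S\ref{sec-sph} we define the homotopical
obstruction and show that it involves only the primes $\ell\le d+1$. In
\S\ref{sec-root} we study root stacks and prove the criterion for
realizability. In \S\ref{sec-conv} we construct the varieties to which the
criterion is applied, and prove the theorem.

\begin{notation}
\begin{anitem}
Varieties are reduced and quasi-projective over $\mathbb C$, and smooth
varieties are equidimensional. Sheaves are taken in the classical topology,
unless they are called \'etale. Constructibility refers to algebraic
stratifications and finitely generated stalks.
\end{anitem}

\begin{anitem}
From now on all functors are derived. We regard derived categories as stable
$\infty$-categories, so that cones and fibers are functorial. We write
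$K/m=K\otimes\Z/m$ and $K^\vee=\mathscr Hom(K,\Z)$. The latter is an
anti-involution of $D^b_c(Y)$. A \textit{multiple} always means a multiple by
a positive integer.
\end{anitem}

\begin{anitem}\label{dual}
For $g:Z\to Y$ we put $C(Z)=g_*\Z$. For $Z'\subset Z$ we let $C(Z,Z')$ be the
fiber of $C(Z)\to C(Z')$. Suppose $X$ is smooth and projective over $Y$, by
which we always mean that $X$ is a smooth variety and $X\to Y$ is a projective
morphism. For $B\subset X$ closed, the dual of $C(X,B)\to C(X)$ is a shift of
the restriction $C(X)\to C(X-B)$. In particular, a morphism is realizable if
and only if its dual is.
\end{anitem}

\begin{anitem}\label{facts}
We use three standard facts.

(a) For constructible sheaves $F,G$ on $Y$, we have $\mathrm{Ext}^i(F,G)=0$
for $i>2d+1$.

(b) For $K\in D^b_c(Y)$ there is an integer $w$ such that $\Hom(K,M)=0$ for
every $M\in D^{\le-w}$, and $\Hom(M,K)=0$ for every $M\in D^{\ge w}$. Here $M$
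need not be constructible.

(c) For $K,M\in D^b_c(Y)$, we have
$\Hom(K,M)\otimes\Q=\Hom(K\otimes\Q,M\otimes\Q)$.

Indeed, after a triangulation, finitely many constructible complexes become
complexes of representations of a finite poset of height $2d$
(\cite{KS}, 8.1, 8.2). This gives (a) and (c). It also gives a finite
resolution of $K$ by finite sums of sheaves $\Z_O$ with $O$ open, whence the
first half of (b). The second half follows from Verdier duality.
\end{anitem}
\end{notation}

\section{Spherical complexes}\label{sec-sph}

In this section we isolate a necessary condition for realizability which is
invisible with rational coefficients.

\begin{blank}
Let $\Sp$ be the sphere spectrum. Complexes of abelian sheaves on $Y$ are the
same as sheaves of $\Z$-module spectra. Since $Y$ is a manifold, equivalences
and connectivity of sheaves of spaces or spectra can be tested on stalks.

Let $I$ be the fiber of the multiplication $\Z\otimes_\Sp\Z\to\Z$. It is a
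$\Z$-bimodule. Its homotopy groups $\pi_sI$ vanish for $s\le0$, are finite,
and have no $\ell$-torsion for $s<2\ell-2$ \cite{Cartan}. For
$K\in D^b_c(Y)$ there is a natural exact triangle of complexes
$$
I\otimes_\Z K\longrightarrow\Z\otimes_\Sp K
\overset{\mu_K}{\longrightarrow}K
\overset{\partial_K}{\longrightarrow}I\otimes_\Z K[1],
$$
where $\Z$ acts through the left-hand factors. We say that $K$ is
\textit{spherical} if $\partial_K=0$, that is, if $\mu_K$ has a $\Z$-linear
section.
\end{blank}

\begin{lemma}\label{nec}
\emph{(i)} If $N\cdot\id_K$ factors through $\Z\otimes_\Sp F$ for a sheaf of
spectra $F$, then $N\partial_K=0$. In particular, $K$ is spherical if and only
if it is a summand of some $\Z\otimes_\Sp F$.

\emph{(ii)} For any morphism of varieties $g:Z\to Y$, the complexes $g_*\Z$
and $g_!\Z$ and their reductions modulo $n$ have the form $\Z\otimes_\Sp F$.
\end{lemma}

\begin{proof}
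(i) The unit $F\to\Z\otimes_\Sp F$ induces a section of
$\mu_{\Z\otimes_\Sp F}$. Now use the naturality of $\partial$.

(ii) For a semi-algebraic open subset $O\subset Y$, the space $g^{-1}(O)$ has
the homotopy type of a finite complex. Hence
$\Z\otimes_\Sp g_*\Sp\to g_*\Z$ is an isomorphism on stalks. If $\overline Z$
is a compactification of $Z$ over $Y$, then
$g_!\Z=C(\overline Z,\overline Z-Z)$ is the fiber of a map induced from
sheaves of spectra. For the reductions, replace $F$ by the cone of $n$ on $F$.
\end{proof}

\begin{proposition}\label{large}
For every $K\in D^b_c(Y)$, the class $\partial_K$ is killed by a power of
$(d+1)!$.
\end{proposition}

\begin{proof}
We use induction on the amplitude of $K$. Let $H=\mathscr H^nK$ be its top
cohomology sheaf. By induction and naturality, some power of $(d+1)!$ times
$\partial_K$ vanishes on $\tau_{<n}K$. It therefore comes from the group
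$\Hom(H[-n],I\otimes_\Z K[1])$.

By (\ref{facts} b), the Postnikov tower of $I$ gives a finite filtration of
this group, whose graded pieces are subquotients of the groups
$$
\Hom\big(H[-n],\ \pi_sI\otimes K[s+1]\big),\qquad s\ge1.
$$
Since $\pi_sI\otimes K$ is constructible and lies in $D^{\le n}$, these vanish
for $s>2d$ by (\ref{facts} a). For $s\le2d$ they are killed by the order of
$\pi_sI$, whose prime factors satisfy $2\ell-2\le2d$.
\end{proof}

\begin{example}\label{steenrod}
For every prime $\ell$ there is an $\ell$-torsion complex, on a suitable $Y$,
which is not spherical.

Let $J\subset H^*(Y,\F_\ell)$ be the annihilator of the identity of $K/\ell$.
We claim that $J$ is stable under the reduced powers $P^i$ if $K$ is spherical
(for $\ell=2$, read $Sq^i$). Indeed, $K/\ell$ is then cut out by an idempotent
$e$ in the graded endomorphism ring of some $\F_\ell\otimes_\Sp F$. This ring
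equals $\Hom^*_\Sp(F,\F_\ell\otimes_\Sp F)$. So the Steenrod algebra acts on
it, and the Cartan formula holds for its structure of
$H^*(Y,\F_\ell)$-module. Suppose that $P^ju\cdot e=0$ for $0\le j<i$. Expand
$P^i(u\cdot e)=0$ and compose with $e$. As $H^*(Y,\F_\ell)$ acts centrally in
the graded sense, we get $P^iu\cdot e=0$. This proves the claim.

Now take $Y=\PP^{4\ell}\times\PP^{4\ell}$, with hyperplane classes $x,y$. Let
$q=(x-\alpha y)(x-\alpha^\ell y)$ with $\alpha\in\F_{\ell^2}-\F_\ell$. Let $K$
be the cone of $q:\Z/\ell[-4]\to\Z/\ell$, regarded in $D^b_c(Y)$. Then
$K/\ell$ is the sum of this cone and its shift, so $q^2\in J\subset(q)$. If
$K$ were spherical, the irreducible polynomial $q$ would divide
$q(x+x^\ell,y+y^\ell)^2$. But at $x=\alpha y$ we have
$q(x+x^\ell,y+y^\ell)=-(\alpha^\ell-\alpha)^2y^{\ell+1}\ne0$.
\end{example}

\section{Root stacks}\label{sec-root}

The aim of this section is (\ref{criterion}). No homotopy theory is used here.

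\begin{blank}
Let $f:X\to Y$ be projective with $X$ smooth. Let $A$ and $B$ be reduced
divisors without common components, such that $A+B$ has simple normal
crossings. Write $j:X-A\to X$ for the inclusion and $\Z_{X-B}$ for the
extension by zero. We put
$$
C(X;A,B)=C(X-A,B-A)=f_*(j_*\Z\otimes\Z_{X-B}).
$$
The second equality holds because $A$ and $B$ are locally defined by disjoint
sets of coordinates.

Let $\pi_n:\mathcal X_n\to X$ be the stack obtained by extracting an $n$-th
root of each component of $A$. It is a smooth Deligne--Mumford stack with
coarse space $X$. It contains $X-A$ as an open substack, and the inverse image
of $B$ still has simple normal crossings. Put
$C(\mathcal X_n,B)=f_*(\pi_{n*}\Z\otimes\Z_{X-B})$. We have a commutative
diagram
$$
\begin{array}{ccccc}
C(X,B)&\longrightarrow&C(\mathcal X_n,B)&\longrightarrow&C(X;A,B)\\
\downarrow&&\downarrow&&\downarrow\\
C(X)&\longrightarrow&C(\mathcal X_n)&\longrightarrow&C(X-A).
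\end{array}
$$
The complexes in the middle are in general not bounded above.
\end{blank}

\begin{lemma}\label{lift}
Let $K\in D^b_c(Y)$, and let $i:K\to C(X;A,B)$ be a morphism, a multiple of
which factors through $C(X,B)$. Then $i$ factors through $C(\mathcal X_n,B)$
for some $n$.
\end{lemma}

\begin{proof}
Let $Q_n$ be the cone of $\pi_{n*}\Z\to j_*\Z$, and put
$R_n=f_*(Q_n\otimes\Z_{X-B})$. These form direct systems, with $n$ ordered by
divisibility. By assumption, the image of $i$ in $\Hom(K,R_1)$ is killed by
some $m\ge1$. So it comes from $\Hom(K,R_1/m[-1])$, and it suffices to show
that
$$
\varinjlim_n\Hom(K,R_n/m[-1])=0.
$$
At a point lying on exactly $k$ components of $A$, the map
$\pi_{n*}\Z/m\to j_*\Z/m$ is the inflation in group cohomology
$$
R\Gamma((\Z/n)^k,\Z/m)\longrightarrow R\Gamma(\Z^k,\Z/m).
$$
This becomes an isomorphism in the limit. The sheaves $\mathscr H^p(Q_n/m)$
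have finite stalks and are constructible for a stratification independent of
$n$. Hence each of them maps to zero at some later stage. The complexes
$Q_n/m$ are uniformly bounded below, so by (\ref{facts} b) only a fixed finite
set of degrees $p$ contributes. The assertion follows.
\end{proof}

\begin{lemma}\label{approx}
Fix $n$ and $K'\in D^b_c(Y)$. There are a smooth variety $X'$, projective over
$Y$, and a $Y$-morphism $X'\to\mathcal X_n$ with the following properties.

\emph{(i)} The inverse image $B'$ of $B$ is a divisor with simple normal
crossings.

\emph{(ii)} Every morphism $r:C(\mathcal X_n,B)\to K'$ factors through a
morphism $r':C(X',B')\to K'$. If a multiple of $r$ factors through
$C(\mathcal X_n)$, then $r'$ can be chosen so that a multiple of it factors
through $C(X')$.
\end{lemma}

\begin{proof}
Let $\mathscr E$ be the direct sum of $\mathscr O$ and the tautological line
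bundles $\mathscr O(A_i/n)$ on $\mathcal X_n$. Let
$p:\mathcal P\to\mathcal X_n$ be the projective bundle of
$\mathscr E^{\oplus s}$, with $s$ large. No non-trivial element of a
stabilizer acts on the fiber of $\mathscr E$ by a scalar. Hence the locus
$\Sigma\subset\mathcal P$ of points with non-trivial stabilizer has
codimension at least $s$.

The bundle $\mathscr O(n)$ descends to the coarse space of $\mathcal P$, where
it is ample over $X$. So this coarse space admits a closed embedding in some
$Y\times\PP^M$. Cut it successively by general hyperplanes of $\PP^M$. By
Bertini's theorem we obtain smooth closed substacks
$$
\mathcal P=\mathcal P_0\supset\mathcal P_1\supset\dots\supset\mathcal P_t=X',
\qquad t=\dim\mathcal P-s+1,
$$
transversal to the strata of the inverse image of $B$. The last one misses
$\Sigma$, so it is a variety, projective over $Y$. This gives (i).

We claim that the fiber of $C(\mathcal P,B)\to C(X',B')$ lies in
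$D^{\ge s-d}$. Let $\mathcal O$ be the complement in $\mathcal P_k$ of
$\mathcal P_{k+1}$ and of the inverse image of $B$. It is smooth of some
dimension $e\ge s$. Let $\pi:\mathcal O\to O$ be its coarse space. The
morphism $g:O\to Y$ is affine, and the fiber of
$C(\mathcal P_k,B)\to C(\mathcal P_{k+1},B)$ is $g_!\pi_*\Z$.

Locally $\mathcal O=[N/G]$ with $N$ smooth and $G$ finite. Then $\pi_*\F_\ell$
is the complex of derived $G$-invariants of the direct image of $\F_\ell$
under the finite map $N\to N/G$. So it lies in perverse degrees $\ge e$. By
Artin's vanishing theorem, $g_!$ is left exact for the perverse $t$-structure
(\cite{BBD}, 4.1.2). Therefore
$$
g_!\pi_*\F_\ell\in{}^pD^{\ge e}(Y)\subset D^{\ge e-d}(Y)
$$
for every prime $\ell$. The stalks of the cohomology sheaves of $g_!\pi_*\Z$
are finitely generated, so the claim follows. The same argument applies with
$B$ omitted.

For $s$ large, (\ref{facts} b) now shows that every morphism from
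$C(\mathcal P,B)$ to $K'$ extends \textit{uniquely} to $C(X',B')$, and
likewise for $C(\mathcal P)$ and $C(X')$. The projective bundle formula gives
a retraction $p_*\Z\to\Z$. It induces compatible retractions
$C(\mathcal P,B)\to C(\mathcal X_n,B)$ and
$C(\mathcal P)\to C(\mathcal X_n)$. Let $r'$ be the extension of the composite
of $r$ with the first retraction. The last assertion of (ii) follows from the
uniqueness of extensions.
\end{proof}

\begin{proposition}\label{twosided}
Let $K\overset{i}{\to}C(X;A,B)\overset{r}{\to}K'$ be morphisms in $D^b_c(Y)$.
Suppose that a multiple of $i$ factors through $C(X,B)$, and that a multiple
of $r$ factors through $C(X-A)$. Then $ri$ is realizable.
\end{proposition}

\begin{proof}
By (\ref{lift}) and (\ref{approx}), we can write $ri$ as a composite
$$
K\overset{i'}{\longrightarrow}C(X',B')\overset{r'}{\longrightarrow}K',
$$
where a multiple of $r'$ factors through $C(X')$. Dualize (\ref{dual}). Up to
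a shift, $r'^\vee$ is a morphism $K'^\vee\to C(X';B',\emptyset)$, a multiple
of which factors through $C(X')$. Apply the two lemmas again, now to
$(X';B',\emptyset)$. We find that $i'^\vee r'^\vee$ factors through a shift of
$C(X'')$, with $X''$ smooth and projective over $Y$. Hence $(ri)^\vee$ is
realizable, and so is $ri$.
\end{proof}

\begin{theorem}\label{criterion}
Let $X_0$ be smooth and projective over $Y$, and let $Z\to X_0$ be any
morphism of varieties. A morphism $i:K\to C(Z)$ in $D^b_c(Y)$ is realizable as
soon as a multiple of it factors through the pullback $C(X_0)\to C(Z)$.
\end{theorem}

\begin{proof}
After replacing $X_0$ by its product with a projective space, we may assume
that $Z$ is closed in a dense open subset $U\subset X_0$. Let
$\alpha:K\to C(X_0)$ restrict to $m\cdot i$ on $Z$, and put
$$
F=\fib\big(C(U)\to C(Z)/m\big).
$$
Thus $F$ is the fiber product of the restriction $C(U)\to C(Z)$ and of the
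multiplication by $m$ on $C(Z)$. The pair $(\alpha|_U,i)$ lifts to a morphism
$\tilde\imath:K\to F$. The second projection $\rho:F\to C(Z)$ satisfies
$\rho\tilde\imath=i$. The first projection $F\to C(U)$ is a rational
isomorphism.

We now exhibit $F$ in the cohomology of a pair. By the construction of Godeaux
and Serre (\cite{Ser}, \S20), there is a smooth complete intersection
threefold with a free linear action of $\mu_m$. Its quotient $V$ has
$H^2(V,\Z)=\Z\oplus\Z/m$, and the torsion is generated by the class of a line
bundle $\mathscr T$. Let $\mathscr L$ be the $m$-th power of a sufficiently
ample line bundle. Then $\mathscr L$ and $\mathscr L\otimes\mathscr T$ embed
$V$ in a product $\Pi$ of two projective spaces, with hyperplane classes
$H_1,H_2$. In the basis $H_1,\ H_2-H_1$, the map $H^2(\Pi)\to H^2(V)$ is the
direct sum of a map $\Z\to\Z$ and of the projection $\Z\to\Z/m$.

Since $H^*(\Pi)$ is free, the arrow $R\Gamma(\Pi)\to R\Gamma(V)$ is isomorphic
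to the direct sum of the arrows it induces on cohomology. It therefore has
$(\Z\to\Z/m)[-2]$ as a direct summand. Tensor this decomposition with the
identity of $C(X_0)$ and with the arrow $C(U)\to C(Z)$, and take fibers. We
see that the sequence
$$
C(X_0)[-2]\longrightarrow F[-2]\longrightarrow C(U)[-2],
$$
whose composite is $m$ times the restriction, is a direct summand of the
sequence
$$
C(X_0\times\Pi,X_0\times V)\longrightarrow M\longrightarrow C(U\times\Pi),
\qquad M=C(U\times\Pi,Z\times V).
$$
So $\tilde\imath$ and $\rho$ give morphisms $i_1:K[-2]\to M$ and
$r_1:M\to C(Z)[-2]$ with $r_1i_1=i[-2]$. Since $F\to C(U)$ is a rational
isomorphism, (\ref{facts} c) shows that a multiple of $i_1$ factors through
$C(X_0\times\Pi,X_0\times V)$, and that a multiple of $r_1$ factors through
$C(U\times\Pi)$.

Finally, choose a projective log resolution $X\to X_0\times\Pi$ which is an
isomorphism over $U\times\Pi-Z\times V$. We require that the inverse image of
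$(X_0-U)\times\Pi$ be a divisor $A$, and that its union with the inverse image
of $Z\times V$ be a simple normal crossings divisor $A+B$. Then $M=C(X;A,B)$
by proper base change. As $B$ maps into $X_0\times V$, a multiple of $i_1$
factors through $C(X,B)$. The map $X-A\to U\times\Pi$ is a proper birational
morphism of smooth varieties, so $C(U\times\Pi)\to C(X-A)$ is split injective.
Hence a multiple of $r_1$ factors through $C(X-A)$. We conclude by
(\ref{twosided}).
\end{proof}

\section{The converse to the decomposition theorem}\label{sec-conv}

\subsection{A highly connected model}

\begin{anitem}\label{sharp}
Let $g:U\to Y$ be a smooth morphism. On sheaves of spaces, $g^*$ has a left
adjoint $g_\sharp$, whose formation commutes with base change
(\cite{Vol}, \S3). Put $h_U=g_\sharp(*)$. Its stalk at $y$ is the homotopy
type of the fiber $U_y$. For a sheaf of spaces $\mathscr F$, let
$\Z[\mathscr F]\in D^{\le0}$ be its chain complex. Then
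$\Z[h_U]=g_!\Z[2\dim U-2d]$ is constructible, and its dual is $C(U)$.
\end{anitem}

\begin{sublemma}\label{model}
Let $X$ be smooth and projective over $Y$. For every large integer $c$, there
are a smooth morphism of varieties $g:U\to Y$ and a split monomorphism
$\gamma:C(X)[-2c]\to C(U)$ such that

\emph{(i)} $g$ has a section, and its fibers are $(2c-2d-1)$-connected;

\emph{(ii)} $\gamma$ factors through $C(\overline U)$, where
$\overline U\supset U$ is a smooth compactification, projective over $Y$.
\end{sublemma}

\begin{proof}
Embed $X$ in $Y\times\PP^q$. Let $T$ be the complement of the zero section in
the vector bundle $\mathscr O_X(-1)^{\oplus(q+1)}$. The Euler class of this
bundle is zero, so $C(X)\to C(T)$ is split injective. The variety $T$ is
closed in $Y\times(\A^{(q+1)^2}-0)$, and hence in $W=Y\times(\A^M-0)$ for all
large $M$. Choose $M$ so that its codimension is $c$.

Let $\sigma$ be a section of a vector bundle $\mathscr V$ on $W$ with zero
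locus $T$, and put
$$
U=\{(w,u,z):\ w\in W,\ u\in\mathscr V_w^\vee,\ z\in\A^1,\quad
\langle u,\sigma(w)\rangle=z(1-z)\}.
$$
The projection $U\to W$ is smooth, and it has the section $u=z=0$. So $g$ is
smooth and has a section. The fiber of $U\to W$ is one affine space if
$w\notin T$, and two affine spaces if $w\in T$.

Let $T_1\subset U$ be defined by $w\in T$ and $z=1$. It is a vector bundle
over $T$, closed and of codimension $c$ in $U$. The map $U-T_1\to W$ is a
submersion with contractible fibers. So it is a weak equivalence over every
point and every open subset of $Y$. In the Gysin triangle
$$
C(T_1)[-2c]\longrightarrow C(U)\longrightarrow C(U-T_1)\simeq C(W),
$$
the second map is therefore split by pullback, and the first is split
injective. We let $\gamma$ be its composite with the shift of
$C(X)\to C(T)\simeq C(T_1)$.

The manifold $(U-T_1)_y$ is $(2M-2)$-connected, and its complement in $U_y$
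has complex codimension at least $c-d$. This gives (i). For (ii), choose a
smooth compactification $\overline T_1$ of $T_1$ over $Y$ which maps to both
$X$ and $\overline U$. Then $\gamma$ factors through the Gysin map
$C(\overline T_1)[-2c]\to C(\overline U)$.
\end{proof}

\subsection{Algebraization}

\begin{sublemma}\label{alg}
Let $g:U\to Y$ be smooth, and let $k\ge0$. Let $\mathscr G$ be the sheaf of
spaces on $U$ defined by a simplicial object in constructible \'etale sheaves
of sets. Then there are a variety $Z$ over $U$, a complex $P\in D^b_c(Y)$ and
a morphism $P\to\Z[g_\sharp\mathscr G]$ with cone in $D^{<-k}$, such that the
dual of the composite $P\to\Z[h_U]$ is the pullback $C(U)\to C(Z)$.
\end{sublemma}

\begin{proof}
Constructible \'etale sheaves of sets are stable under finite limits, and each
of them is a quotient of an affine \'etale $U$-scheme. So the usual inductive
construction gives a hypercover $Z_\bullet\to\mathscr G$ in which every $Z_p$
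is an affine variety, \'etale over $U$. Then $g_\sharp\mathscr G$ is the
colimit of the $h_{Z_p}$.

For a non-empty subset $S\subset\{0,\dots,k\}$, put $Z_S=Z_{|S|-1}$. For
$S'\subset S$, write $z\mapsto z_{S'}$ for the face map $Z_S\to Z_{S'}$. Let
$P$ be the colimit of the finite diagram of the $\Z[h_{Z_S}]$. This colimit is
the $k$-skeleton of the simplicial object $\Z[h_{Z_\bullet}]$
(\cite{Lur}, 1.2.4.17). So the cone of $P\to\Z[g_\sharp\mathscr G]$ lies in
$D^{<-k}$. It remains to realize $P^\vee=\varprojlim C(Z_S)$ by a single
variety.

Choose closed embeddings $\varphi_S:Z_S\to\A_S$ in affine spaces. Let
$Z'_S\subset U\times\prod_{S'}\A_{S'}$ consist of the points $(u,(a_{S'}))$
for which there is $z\in Z_S$ above $u$ with $a_{S'}=\varphi_{S'}(z_{S'})$ for
all $S'\subset S$. This is a closed subvariety, and a trivial vector bundle
over $Z_S$. For $S'\subset S$ we have $Z'_S\subset Z'_{S'}$, compatibly with
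the face map.

Let $\Delta\subset\A^{k+1}$ be the hyperplane $\sum t_i=1$, and let
$\Delta^S$ be its face on which $t_i=0$ for $i\notin S$. Put
$$
Z=\bigcup_SZ'_S\times\Delta^S\ \subset\ U\times\prod_{S'}\A_{S'}\times\Delta.
$$
Cover $Z$ by the open subsets $O_i=\{\mathrm{Re}\,t_i>0\}$, and put
$O_S=\bigcap_{i\in S}O_i$. Forgetting $t$ gives a map $O_S\to Z'_S$. It is a
homotopy equivalence over $U$, as one sees by moving $t$ along a segment to
the barycenter of $\Delta^S$. These maps are compatible as $S$ varies. By
Mayer--Vietoris,
$$
C(Z)\simeq\varprojlim C(O_S)\simeq\varprojlim C(Z_S),
$$
compatibly with the maps from $C(U)$.
\end{proof}

\subsection{The proof}

\begin{subtheorem}\label{general}
A complex $K\in D^b_c(Y)$ is realizable if and only if $K\otimes\Q$ is
semi-simple of geometric origin and $K$ is spherical. More precisely, suppose
that $K\otimes\Q$ is semi-simple of geometric origin, and let $N$ be an
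integer. Then $N\cdot\id_K$ is realizable if and only if $N\partial_K=0$.
\end{subtheorem}

\begin{proof}
Necessity follows from the decomposition theorem and (\ref{nec}). So assume
that $K\otimes\Q$ is semi-simple of geometric origin and that $N\partial_K=0$.

By duality, $K^\vee\otimes\Q$ is a summand of a finite sum of shifts of
complexes $C(X_i)\otimes\Q$, with $X_i$ smooth and projective over $Y$.
Multiplying the $X_i$ by abelian varieties, we can make all the shifts equal
and all the dimensions equal. Let $X$ be their disjoint union. After shifting
$K$, we obtain from (\ref{facts} c) a morphism $\alpha:K^\vee\to C(X)$ which
is rationally split injective.

Choose $w>2d$ as in (\ref{facts} b), and such that $K\in D^{[-w,w]}$. Take $U$
and $\gamma$ as in (\ref{model}), with $c\ge2w+2$. Put
$$
L=K[2c],\qquad\Gamma=\Omega^\infty L,\qquad t=3c.
$$
Thus $\Gamma$ is the Eilenberg--MacLane sheaf of spaces of $L$. The stalks of
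$h_U$ and $\Gamma$ are $(2c-w-1)$-connected, and
$$
2c+w<t\le2(2c-w)-2.
$$
In particular:

$(*)$ a morphism from $L$ lifts along any morphism of complexes whose cone
lies in $D^{<-t}$.

Let $a:\Z[h_U]\to L$ be the dual of $\gamma\circ\alpha[-2c]$. We also write
$a$ for the adjoint map $h_U\to\Gamma$.

\medskip
\textit{Step 1: a section of $a$ up to a multiple.} The section of $g$ gives
$h_U$ a base point. Let $E=\Sigma^\infty h_U$, so that
$\Z[h_U]=\Z\oplus(\Z\otimes_\Sp E)$. The morphism $a$ vanishes on the first
summand, since $H^{2c}(Y,K)=0$. It is rationally split surjective. So there is
$b:L\to\Z\otimes_\Sp E$ such that $ab$ is a multiple of the identity.

Let $\tau$ denote the truncation which kills the homotopy sheaves above degree
$t$. Then $L=\tau L$. The stable homotopy groups of spheres are finite in
positive degrees. Hence the cone of the Hurewicz map
$\tau E\to\tau(\Z\otimes_\Sp E)$ has finitely many non-zero homotopy sheaves,
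each killed by an integer, and a multiple of its identity is zero. So a
multiple of $\tau b$ lifts to a map of sheaves of spectra $\beta:L\to\tau E$.
We have $a\beta=m\cdot\id_L$ for some $m\ge1$.

\medskip
\textit{Step 2: dividing $a$ by $m$.} Form the fiber products of sheaves of
spaces
$$
\mathscr X=h_U\times_{a,\Gamma,m}\Gamma,\qquad
\mathscr X'=\Omega^\infty\tau E\times_{a,\Gamma,m}\Gamma.
$$
By Freudenthal's theorem, applied on stalks, $h_U\to\Omega^\infty\tau E$ is
$(t+1)$-connected. So is its base change $\mathscr X\to\mathscr X'$. The pair
$(\Omega^\infty\beta,\id)$ defines a section of the second projection
$\mathscr X'\to\Gamma$.

Let $\epsilon:\Z[\Gamma]\to L$ be the counit. On reduced chains it is the
composite
$$
\Z\otimes_\Sp\Sigma^\infty\Gamma\longrightarrow\Z\otimes_\Sp L
\overset{\mu_L}{\longrightarrow}L.
$$
The cone of the first map lies in $D^{<-t}$, again by Freudenthal's theorem.
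Since $N\partial_L=0$, the morphism $N\cdot\id_L$ lifts along $\mu_L$. By
$(*)$ it then lifts along $\epsilon$. Compose this lift with
$\Z[\Gamma]\to\Z[\mathscr X']$ and use $(*)$ once more. We obtain a
factorization
$$
N\cdot\id_L:\quad L\longrightarrow\Z[\mathscr X]
\overset{a'}{\longrightarrow}L,
$$
where $a'$ is the composite of the second projection with $\epsilon$. By the
definition of $\mathscr X$, the morphism $ma'$ is the composite of
$\Z[\mathscr X]\to\Z[h_U]$ with $a$.

\medskip
\textit{Step 3: passing to a variety.} The sheaf $\mathscr X$ is the fiber of
$h_U\to\Omega^\infty(L/m)$. This map corresponds to a morphism
$\bar a:\Z/m\to g^*L/m$ in $D^b_c(U,\Z/m)$. Let $Q$ be the fiber of $\bar a$.
Then $Q\in D^{\le0}$ and $\mathscr H^0Q=\Z/m$. Let $\mathscr G$ be the part of
$\Omega^\infty Q$ lying over $1\in\Z/m$. It is the sheaf of null-homotopies of
$\bar a$. The natural map $g_\sharp\mathscr G\to\mathscr X$ is an equivalence,
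because on both sides the stalk at $y$ is the homotopy fiber of
$U_y\to\Omega^\infty(L_y/m)$.

By Artin's comparison theorem, the \'etale and classical categories
$D^b_c(U,\Z/m)$ are equivalent (\cite{BBD}, 6.1.2). So $Q$ comes from a
constructible \'etale complex. The latter can be represented by a complex of
constructible sheaves in degrees $\le0$ (\cite{SGA}, Rapport, 4.7). By the
Dold--Kan correspondence, $\mathscr G$ satisfies the hypothesis of
(\ref{alg}).

Take $Z$ and $P$ as in that lemma, with $k=t$. By $(*)$, the factorization of
Step 2 passes through $P$. Dualizing, we write $N\cdot\id$ as a composite
$$
L^\vee\overset{i}{\longrightarrow}C(Z)\longrightarrow L^\vee,
$$
in which $m\cdot i$ is the pullback to $Z$ of $\gamma\circ\alpha[-2c]$. By
(\ref{model} ii), the morphism $m\cdot i$ factors through
$C(\overline U)\to C(Z)$. So $i$ is realizable by (\ref{criterion}). Hence
$N\cdot\id_{L^\vee}$ is realizable, and so is $N\cdot\id_K$.
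\end{proof}

\begin{proof}[Proof of \emph{(\ref{main})}]
That (ii) implies (i) is the decomposition theorem. Assume (i). By
(\ref{large}) and (\ref{general}), a power of $(d+1)!$ times $\id_K$ factors
through a shift of $C(X)$, with $X$ smooth and projective over $Y$. Embed $X$
in $Y\times\PP^M$ with codimension at least $2$, and let $\widetilde X$ be the
blow-up along $X$. It is smooth and connected, and $C(X)[-2]$ is a summand of
$C(\widetilde X)$. Now tensor with $\Lambda$.
\end{proof}

\begin{subcorollary}
\emph{(i)} For every morphism of varieties $g:Z\to Y$ and every $n\ge1$, the
complexes $g_*(\Z/n)$ and $g_!(\Z/n)$ are realizable.

\emph{(ii)} Every constructible sheaf $F$ of finite abelian groups on $Y$ is a
direct summand of $R^kf_*\Z$, for some $k$ and some projective $f:X\to Y$ with
$X$ smooth.

\emph{(iii)} Let $\ell>d+1$ be a prime, and let $K\in D^b_c(Y,\F_\ell)$. Then
$K$ is realizable as an object of $D^b_c(Y)$. It is an $\F_\ell$-linear
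summand of some $f_*\F_\ell[n]$, with $f$ as in \emph{(ii)}, if and only if
the multiplication $\F_\ell\otimes_\Z K\to K$ has an $\F_\ell$-linear section.
\end{subcorollary}

\begin{proof}
(i) These complexes are rationally zero, and they are spherical by
(\ref{nec}).

(ii) Let $n$ kill $F$. Let $\mathscr B$ be the $2$-skeleton of the nerve of
$F$, and let $K$ be its reduced chain complex with coefficients in $\Z/n$.
Then $K$ is bounded, constructible, spherical and rationally zero, and
$\mathscr H^{-1}K=F$.

(iii) The class $\partial_K$ is killed by $\ell$ and by a power of $(d+1)!$,
so it is zero. Thus $K$ is a summand of some $f_*\Z[n]$, and
$\F_\ell\otimes_\Z K$ is a summand of $f_*\F_\ell[n]$. This proves that the
condition is sufficient. It is necessary because it holds for
$\F_\ell\otimes_\Z f_*\Z$ and passes to summands.
\end{proof}

\begin{subremark}
The support of $K$ may be arbitrarily singular, but the smoothness of $Y$
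cannot be dropped. Suppose that $Y$ is the union of two lines meeting at a
point, and that $X$ is smooth. Then $f_*\Z$ is a sum of two complexes, each
supported on one line. The constant sheaf $\Z/\ell$ on $Y$ has endomorphism
ring $\F_\ell$ and full support, so it is not a summand.
\end{subremark}

Our argument uses the classical topology and embedded resolution of
singularities. We have not treated the $\ell$-adic analogue over other fields.

\end{document}
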